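\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{geometry}
\usepackage{algorithm,algpseudocode}
\allowdisplaybreaks[4]

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\title{Complexity of nonsmooth convex optimization with linear memory\\ via multi-extrapolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The subgradient method minimizes a $1$-Lipschitz convex function over the unit ball of $\R^d$ to accuracy $\epsilon$ with $\cO(\epsilon^{-2})$ queries and $\cO(d\log(1/\epsilon))$ bits of memory. Whether fewer queries suffice without more memory is one half of an open problem of Woodworth and Srebro. For the closely related feasibility problem, Blanchard proved that the exponent $2$ cannot be lowered. We show that for convex minimization it can be halved: a randomized method uses $\cO(\sqrt d\,\epsilon^{-1}\log(d/\epsilon))$ subgradient queries and $\cO(d\log(d/\epsilon))$ bits. Up to logarithmic factors, this improves on $\epsilon^{-2}$ for every $d\ll\epsilon^{-2}$, which is the whole range in which any improvement is possible, even with unlimited memory. The method is a momentum method whose updates are accepted at random. The acceptance probability comes from the multi-extrapolation scheme of He, Lu, Sun and Deng, applied to a Gaussian weight on the momentum instead of the gradient of the objective. The same bound holds for stochastic subgradients of functions with a common minimizer, and there it is optimal up to the logarithm.
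\end{abstract}

\noindent{\small \textbf{Keywords:} Nonsmooth convex optimization, memory--query trade-off, momentum, extrapolation, first-order oracle complexity}

\medskip

\noindent{\small {\bf Mathematics Subject Classification:} 90C25, 90C60, 68Q25, 68W20}

\section{Introduction}

This paper studies the nonsmooth convex problem
\begin{align}\label{prob}
f^*:=\min_{x\in\cB} f(x),\qquad \cB:=\{x\in\R^d:\|x\|\le1\},
\end{align}
where $f:\R^d\to\R$ is convex and $1$-Lipschitz, and is accessed through an oracle that returns a subgradient. We ask how many queries are needed to reach accuracy $\epsilon$ when the algorithm may store only a constant number of vectors, each with logarithmic precision. We refer to this as \textit{linear memory}.

Two classical approaches to \eqref{prob} lie at opposite extremes. The subgradient method makes $\cO(\epsilon^{-2})$ queries and can be run with $\cO(d\log(1/\epsilon))$ bits, which is the least memory possible \cite{WS19}. Its query bound is optimal once $d$ is of order $\epsilon^{-2}$ or larger, also among randomized algorithms \cite{NY83,GKNS21}. In lower dimension, cutting-plane methods need only $\widetilde{\cO}(d)$ queries, but they store $\widetilde{\cO}(d^2)$ bits \cite{NY83,Vai96}. Woodworth and Srebro \cite{WS19} posed the problem of determining the trade-off between the two resources. In particular, can either approach be improved in one resource without paying in the other?

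For cutting-plane methods the answer is negative. Marsden, Sharan, Sidford and Valiant \cite{MSSV22} showed that at accuracy $1/\mathrm{poly}(d)$, an algorithm with $d^{1.25-\kappa}$ bits needs $\widetilde\Omega(d^{1+4\kappa/3})$ queries. Superlinear query bounds were then proved for all memory sizes $d^{2-\kappa}$, in \cite{BZJ23a} for deterministic algorithms and in \cite{CP23} for randomized algorithms at quasipolynomially small accuracy. These bounds concern the exponent of $d$ and leave the exponent of $1/\epsilon$ undetermined.

For the subgradient method the evidence also pointed to a negative answer. Blanchard \cite{Bla24} considered the feasibility problem, in which a separation oracle describes a convex subset of $\cB$ containing a ball of radius $\epsilon$. He proved that for $\epsilon\ge e^{-d^{o(1)}}$ and $\kappa\in[0,1/4]$, a randomized algorithm either uses $d^{1+\kappa}$ bits or makes $d^{-2\kappa}\epsilon^{-2(1-4\kappa)+o(1)}$ queries. Hence the exponent $2$ is optimal for feasibility in linear memory. On the algorithmic side, the recursive cutting-plane method of \cite{BZJ23b} can be run in linear memory with $(C\log(1/\epsilon))^d$ queries, which beats $\epsilon^{-2}$ only when $\epsilon\le d^{-\Omega(d)}$. Randomized smoothing with acceleration \cite{DBW12} takes $\cO(d^{1/4}/\epsilon)$ iterations, but still draws $\epsilon^{-2}$ subgradients in total. We know of no earlier linear-memory method for \eqref{prob} with $\mathrm{poly}(d)\,\epsilon^{-c}$ queries for any $c<2$. This leaves the following questions.
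\begin{itemize}
\item Is the subgradient method optimal among linear-memory methods for \eqref{prob}, as it is for feasibility?
\item If it is not, how small must $\epsilon$ be, relative to $d$, before it can be beaten?
\end{itemize}

We answer both questions for randomized algorithms. The main tool comes from a different subject. He, Lu, Sun and Deng \cite{HLSD25}, building on \cite{CM20,He24}, accelerate stochastic nonconvex optimization by \textit{multi-extrapolation}. They combine gradients at several extrapolated points, with weights that solve a Vandermonde system, so that the bias of a momentum estimator cancels to high order. This requires a highly smooth objective, and our $f$ is not even differentiable. We therefore apply the cancellation to the weight $e^{-\|v\|^2/2}$ on the momentum $v$, which is analytic whatever $f$ is. The result is a rule for accepting momentum updates under which the irregularity of the subgradients does not build up in the momentum. Table~\ref{tab} compares the resulting bound with earlier ones.

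\begin{table}[htbp]
\centering
\caption{Queries and memory for $d\le\epsilon^{-2}$, with $\lambda=\log(1/\epsilon)$.}
\smallskip
\begin{tabular}{llll}
\hline
result & problem & queries & bits\\
\hline
subgradient method \cite{NY83,WS19} & minimization & $\cO(\epsilon^{-2})$ & $\cO(d\lambda)$\\
cutting planes \cite{NY83,Vai96} & minimization & $\cO(d\lambda)$ & $\widetilde{\cO}(d^2)$\\
recursive cutting planes \cite{BZJ23b} & minimization & $(C\lambda)^d$ & $\cO(d\lambda)$\\
lower bound \cite{Bla24}, $\epsilon\ge e^{-d^{o(1)}}$ & feasibility & $d^{-2\kappa}\epsilon^{-2(1-4\kappa)+o(1)}$ & $<d^{1+\kappa}$\\
\hline
Algorithm \ref{alg} (this paper) & minimization & $\cO(\sqrt d\,\epsilon^{-1}\lambda)$ & $\cO(d\lambda)$\\
\hline
\end{tabular}
\label{tab}
\end{table}

Our contributions are as follows.
\begin{itemize}
\item We give a \textit{linear-memory method with $\cO(\sqrt d\,\epsilon^{-1}\log(d/\epsilon))$ queries} for \eqref{prob}. It works in finite precision and does not use function values. Thus the subgradient method is not Pareto-optimal for convex minimization, and in linear memory minimization is polynomially easier than feasibility.
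\item We locate the \textit{threshold for improvement}. Up to logarithmic factors, linear memory suffices to beat $\epsilon^{-2}$ exactly when unlimited memory does, namely when $d\ll\epsilon^{-2}$.
\item We prove the same bound for \textit{stochastic subgradients under interpolation}, together with a lower bound that matches it up to the logarithm and holds for any amount of memory.
\end{itemize}
We do not determine the full trade-off asked for in \cite{WS19}. We have no matching lower bound for the exact oracle, and the deterministic case remains open. The paper is theoretical, and its numerical constants are not optimized.

Section~\ref{sec:not} fixes the notation and the model. Section~\ref{sec:method} derives the acceptance rule, states the method and its complexity, and discusses the earlier ideas that it uses. Section~\ref{sec:proofs} contains the proofs, which rely on none of the cited results.

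\section{Notation and assumptions}\label{sec:not}

The Euclidean norm and inner product are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $\Pi$ is the projection onto $\cB$. We put $r(x)=x/\|x\|$ if $\|x\|>1$ and $r(x)=0$ otherwise. For $\delta>0$, the random vector $\mathrm{round}_\delta(x)$ is obtained by moving each coordinate of $x$ to one of the two adjacent multiples of $\delta$, with the probabilities that make its mean equal to $x$. The vector $\mathrm{trunc}_\delta(x)$ is obtained by rounding each coordinate toward zero to a multiple of $\delta$. Both operations move $x$ by at most $\delta\sqrt d$, and the second maps $\cB$ into $\cB$. The Shannon entropy of a finitely supported random variable $X$, in natural logarithms, is $H(X)$. The notation $\widetilde{\cO}$ hides logarithmic factors.

We measure memory as in \cite{WS19,MSSV22}. An algorithm with $m$ bits of memory carries a string of $m$ bits from one query to the next. Each query, and the output, is a function of the string. After a query, the string is replaced by a function of the old string, the answer, and fresh random numbers. The computation of these functions is not restricted.

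All results are proved under the following assumption.

\begin{assumption}\label{asp}
\begin{enumerate}[{\rm (a)}]
\item $f(x)=\E[f(x;\xi)]$, where every $f(\cdot;\xi):\R^d\to\R$ is convex and $1$-Lipschitz.
\item A query at $x\in\R^d$ returns $G(x;\xi)\in\partial f(x;\xi)$, where $G$ is a fixed measurable map and $\xi$ is a fresh independent sample.
\item Some $x^*\in\cB$ minimizes every $f(\cdot;\xi)$ over $\cB$.
\end{enumerate}
\end{assumption}

\begin{remark}
(i) The main case is the exact oracle, in which $\xi$ takes a single value. Then (c) holds automatically, and Assumption~\ref{asp} is the standard setting of \eqref{prob}. For a general $\xi$, (c) is known as interpolation. A Lipschitz constant $L_f$ and a radius $R$ are covered by replacing $\epsilon$ with $\epsilon/(L_fR)$.

(ii) Our method may query points outside $\cB$. This can be avoided if an exact oracle also returns values and $|f(0)|\le1$. Put $t=\max\{1,\|x\|\}$, $u=x/t$ and $\tilde f(x)=t(f(u)+3)-3$. For the returned $g\in\partial f(u)$, the number $\nu=f(u)+3-\langle g,u\rangle$ lies in $[0,4]$, and $\tilde f(y)+3\ge\langle g,y\rangle+\nu\max\{1,\|y\|\}$ for all $y$, with equality at $y=x$. So $g+\nu r(x)$ is a subgradient of $\tilde f$ at $x$. Hence $\tilde f$ is a convex $5$-Lipschitz function that equals $f$ on $\cB$, and one query in $\cB$ yields a subgradient of it at any point.
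\end{remark}

\section{A linear-memory method based on multi-extrapolation}\label{sec:method}

The method moves a point $x$ with a momentum $v$ that has no damping factor. From time to time it queries a subgradient, scales it to a vector $c$ of length at most $s$, and proposes the update $v\mapsto v-c$, which we call a \textit{kick}. We first explain how to decide whether a kick is accepted.

\subsection{A multi-extrapolated acceptance rule}\label{subsec:rule}

The identity behind \cite{HLSD25} is the following. If $\sum_{t=1}^p\theta_t/\gamma_t^j=1$ for $j=1,\ldots,p$, then every smooth map $\Phi$ satisfies
\[
\Phi(v+u)-\Phi(v)=\sum_{t=1}^p\theta_t\big(\Phi(v+u/\gamma_t)-\Phi(v)\big)+\cO(\|u\|^{p+1}).
\]
In words, one short step is reproduced to order $p$ by $p$ long steps. We need the limit in which the short step is infinitesimal and the long steps are $c,2c,\ldots,pc$. After rescaling, the Vandermonde system and its solution are
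\begin{align}\label{vander}
\begin{bmatrix}1&2&\cdots&p\\ 1&2^2&\cdots&p^2\\ \vdots&\vdots&&\vdots\\ 1&2^p&\cdots&p^p\end{bmatrix}
\begin{bmatrix}\theta_1\\ \theta_2\\ \vdots\\ \theta_p\end{bmatrix}
=\begin{bmatrix}1\\0\\ \vdots\\0\end{bmatrix},
\qquad \theta_t=\frac{(-1)^{t-1}}{t}\binom pt .
\end{align}

We apply these weights to $\varphi(v)=e^{-\|v\|^2/2}$. With $\ell=\langle c,v\rangle$ and $\sigma=\|c\|^2$, define
\begin{align}\label{def:psi}
e_t(\ell,\sigma):=e^{-t\ell-t^2\sigma/2}=\frac{\varphi(v+tc)}{\varphi(v)},\qquad
\psi(\ell,\sigma):=\sum_{t=1}^p\theta_t\sum_{j=0}^{t-1}e_j(\ell,\sigma).
\end{align}
Writing each long difference as a telescoping sum of unit differences gives
\begin{align}\label{flow}
\langle c,\nabla\varphi(v)\rangle\approx\sum_{t=1}^p\theta_t\big(\varphi(v+tc)-\varphi(v)\big)
=\psi(\ell+\sigma,\sigma)\,\varphi(v+c)-\psi(\ell,\sigma)\,\varphi(v).
\end{align}
The left side is the rate at which the density $\varphi$ changes under the continuous force $-c$. The right side is the rate at which it changes when the kick $v\mapsto v-c$ is made at rate $\psi$. The weights $\theta_t$ alternate in sign, but $\psi$ turns out to be close to $1$ when $\ell$ and $\sigma$ are small, so it can be used as a rate. A single kick of finite size, which costs one query, then imitates a continuous force to order $p$.

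For large $|\ell|$ we clip the first argument. Throughout the paper,
\begin{align}\label{def:a}
p\ge4,\qquad s:=\frac{1}{30\sqrt p},\qquad
a(\ell,\sigma):=\psi\big(\max\{-\tfrac15,\min\{\ell,\tfrac15\}\},\sigma\big)\quad\forall \ell\in\R,\ \sigma\in[0,s^2].
\end{align}
Lemma~\ref{lem:psi} shows that $4/5\le a\le6/5$, so that $a/2$ is a probability.

\subsection{The method and its complexity}\label{subsec:alg}

Algorithm~\ref{alg} runs in stages. Each stage starts with zero momentum and stops at a random time. In each step of stage $j$, a query is made only with a small probability $\gamma_j$, and this probability is the only parameter that changes between stages. All vectors that are stored lie on fixed lattices.

\begin{algorithm}[!htbp]
\caption{A subgradient method with multi-extrapolated acceptance of momentum updates}
\label{alg}
\begin{algorithmic}[0]
\State \textbf{Input:} order $p$, mesh $\delta$, step size $h$, stage length $M$, query probabilities $\gamma_1,\ldots,\gamma_J$.
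\State \textbf{Initialize:} $y^0=0$, and $s$, $a$ as in \eqref{def:a}.
\For{$j=1,\ldots,J$}
\State Set $x^0=y^{j-1}$ and $v^0=0$. Draw $\iota\in\{1,\ldots,M\}$ with $\mathbb P(\iota=k)\propto M+1-k$.
\For{$k=1,\ldots,\iota$}
\State Move: $x^k=x^{k-1}+hv^{k-1}$ and $v^k=v^{k-1}$.
\If{a coin with success probability $\gamma_j$ succeeds}
\State Query the oracle at $x^k$ and set $c=\mathrm{round}_\delta\big(\tfrac s4(G(x^k;\xi)+r(x^k))\big)$.
\State With probability $\tfrac12a\big(\langle c,v^{k-1}\rangle,\|c\|^2\big)$, replace $v^k$ by $v^{k-1}-c$.
\EndIf
\EndFor
\State Set $y^j=\mathrm{trunc}_{h\delta}(\Pi(x^\iota))$.
\EndFor
\State \textbf{Output:} $y^J$.
\end{algorithmic}
\end{algorithm}

The next theorem is our main result. It is proved in Subsection~\ref{subsec:pf-upper}.

\begin{theorem}[{\bf complexity with linear memory}]\label{thm:upper}
Let Assumption~\ref{asp} hold, let $\epsilon\in(0,1)$, and define
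\begin{align}\label{def:L}
L:=\big\lceil\log_2(2^{15}d/\epsilon)\big\rceil,\qquad \Lambda:=2^L,\qquad S:=25dL,\qquad J:=\big\lceil\log_{7/6}(1/\epsilon)\big\rceil .
\end{align}
Run Algorithm~\ref{alg} with
\begin{align}\label{params}
p=2L,\qquad \delta=\Lambda^{-8},\qquad M=\Lambda^4,\qquad h=\frac{1}{M\sqrt S},\qquad
\gamma_j=\frac{2^{15}\sqrt d\,L}{M}\Big(\frac76\Big)^{j-1}.
\end{align}
Then the algorithm uses $\cO(dL)$ bits of memory, makes at most $2^{18}\sqrt d\,L/\epsilon$ queries in expectation, and returns $y^J\in\cB$ with
\[
\E[f(y^J)]-f^*\le\epsilon .
\]
If it is stopped, with output $0$, before it exceeds $2^{21}\sqrt d\,L/\epsilon$ queries, then the expected error is at most $2\epsilon$.
\end{theorem}

\begin{remark}
(i) Let $\epsilon\le1/2$ and $d\le\epsilon^{-2}$. Then $L=\cO(\log(1/\epsilon))$, so the memory is within a constant factor of that of the subgradient method. The number of queries is $o(\epsilon^{-2})$ whenever $d\log^2(1/\epsilon)=o(\epsilon^{-2})$. For example, at $\epsilon=d^{-4}$ it drops from $d^8$ to $\cO(d^{4.5}\log d)$. For $\epsilon=d^{-k}$ with $k$ a large constant, it is polynomially below the lower bound of \cite{Bla24} for feasibility. A guarantee with constant probability follows from Markov's inequality.

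(ii) The momentum is constant between queries, so the steps without a query can be skipped by drawing one geometric random variable. Each query then costs $\cO(d+p)$ real arithmetic operations and evaluations of the exponential.

(iii) The following informal count shows the role of the order $p$. A stage with $N$ queries reaches accuracy of order $\sqrt S/(sN)$, provided that the errors in \eqref{flow} add up to $\cO(S)$. For $p=1$ we have $\psi\equiv1$, and the error per query is of order $s^2$. This forces $s^2\lesssim S/N$ and gives back the classical accuracy $1/\sqrt N$. With $p=2L$, the error per query is $3^{-p}$, although $s$ is only logarithmically small.
\end{remark}

\begin{remark}
Several ingredients besides the extrapolation have earlier sources.

(i) Straight-line motion with random velocity jumps that preserve a Gibbs law underlies the bouncy particle sampler \cite{PW12,BVD18}. The closest construction known to us is that of Monmarch\'e, Rousset and Zitt \cite{MRZ23}, whose exact Gaussian jumps approximate Hamiltonian dynamics. Lu and Wang \cite{LW22} proved accelerated $L^2$ convergence rates for samplers of this kind, and their result suggested to us that the exponent $1$ might be attainable. Our kicks do not depend on $v$ except through their acceptance, which keeps the state on a lattice. Our proof needs no mixing estimate and no warm start.

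(ii) Restarted frictionless Hamiltonian flow is known to give accelerated rates for smooth convex functions \cite{FW25,Wang26}. Lemma~\ref{lem:stage} is a discrete form of the classical virial argument for this flow. We recall the triangular time weights from \cite{Wang26}.

(iii) Lemma~\ref{lem:entropy} is a discrete instance of the entropy production inequality of stochastic thermodynamics \cite{Sei05}. We use it to bound the growth of the energy by the number of bits that the algorithm stores.
\end{remark}

\subsection{A lower bound under interpolation}\label{subsec:lower}

Under Assumption~\ref{asp} in its general form, the query bound of Theorem~\ref{thm:upper} cannot be improved by more than a logarithmic factor when $d\le\epsilon^{-2}$. The proof, given in Subsection~\ref{subsec:pf-lower}, is the standard argument based on unseen coordinates (compare \cite{SST10}).

\begin{theorem}[{\bf lower bound for any memory}]\label{thm:lower}
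Let $\epsilon\in(0,1/4]$. Suppose that a randomized algorithm makes at most $N$ queries and returns $\hat x$ with $\E[f(\hat x)]-f^*\le\epsilon$ on every instance satisfying Assumption~\ref{asp}. Then
\[
N\ge\frac1{31}\min\Big\{\frac{\sqrt d}{\epsilon},\frac1{\epsilon^2}\Big\}.
\]
\end{theorem}

\begin{remark}
The hard instances are stochastic, so Theorem~\ref{thm:lower} says nothing about the exact oracle. It does show that a better bound for that oracle must use more than the two properties used here. The first is that the mean answer is a subgradient of a fixed function (Lemma~\ref{lem:potential}). The second is that each individual answer has a nonnegative inner product with $x-x^*$ (Lemma~\ref{lem:stage}). A general stochastic oracle has only the first property, and requires $\Omega(\epsilon^{-2})$ queries even for $d=1$ \cite{NY83}. A separation oracle has only the second, and is subject to the bound of \cite{Bla24}.
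\end{remark}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof overview and technical lemmas}

Define the penalized functions and the optimality gap by
\[
F(x;\xi):=f(x;\xi)+\max\{\|x\|-1,0\},\qquad \Delta(x):=\E[F(x;\xi)]-f^* .
\]
As in \cite{HLSD25}, we follow a potential that adds a measure of the momentum to the objective. Within one stage it is
\begin{align}\label{def:pot}
\cP_k:=\E\Big[\frac{\Delta(x^k)}{\tau}+\frac{\|v^k\|^2}{2}\Big]-H(x^k,v^k),
\end{align}
where $\tau>0$ is fixed in \eqref{def:tau}. We call the expectation in \eqref{def:pot} the \textit{energy}.

The proof has three steps. First, the acceptance rule makes $\cP_k$ almost nonincreasing (Lemmas~\ref{lem:psi}--\ref{lem:entropy} and~\ref{lem:potential}). Second, the entropy is at most $S$ because the state fits in $\cO(S)$ bits (Lemma~\ref{lem:range}), so the energy rises by only about $S$ during a whole stage. Third, convexity forces a constant fraction of the energy to be kinetic on average, and that fraction is discarded at the restart (Lemma~\ref{lem:stage}).

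In the first two lemmas $\sigma\in[0,s^2]$ is fixed and omitted from the notation. Note that $s^2\le1/3600$. The first lemma quantifies \eqref{flow}.

\begin{lemma}\label{lem:psi}
For all $|\ell|\le1/5$,
\begin{align}
&\big|\ell+e_1(\ell)\psi(\ell+\sigma)-\psi(\ell)\big|\le3^{-p},\label{residual}\\
&\tfrac38\le\psi'(\ell)\le\tfrac58,\qquad |\psi(0)-1|\le2\sigma.\label{slope}
\end{align}
Consequently $a$ is nondecreasing and $\frac58$-Lipschitz on $\R$, and $\frac45\le a\le\frac65$.
\end{lemma}

\begin{proof}
The weights in \eqref{vander} satisfy the polynomial identity
\begin{align}\label{poly}
\sum_{t=1}^p\theta_t(1-y^t)=\sum_{j=1}^p\frac{(1-y)^j}{j},
\end{align}
since both sides vanish at $y=1$ and have derivative $((1-y)^p-1)/y$. Let $\zeta$ be a standard normal variable, and put $z=\ell+\mathrm i\sqrt\sigma\,\zeta$ and $\omega=1-e^{-z}$. Then $\E[z]=\ell$ and $\E[e^{-tz}]=e_t(\ell)$. Dividing \eqref{poly} by $1-y$ and substituting $y=e^{-z}$ gives
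\begin{align}\label{psi-rep}
\psi(\ell)=\sum_{j=0}^{p-1}\frac{\E[\omega^j]}{j+1}.
\end{align}
For $1\le j\le p+1$ we have $(\E|\zeta|^j)^{1/j}\le\sqrt j$ and $\sqrt{\sigma j}\le1/20$, so $(\E|z|^j)^{1/j}\le1/4$. Also $|1-e^{-u}|\le e^{1/5}|u|$ for all $u$ on the segment from $0$ to $z$. As $e^{1/5}/4<1/3$, it follows that
\begin{align}\label{moments}
\E|\omega|^j\le3^{-j}\qquad\forall\, 1\le j\le p+1.
\end{align}

We first prove \eqref{residual}. Since $e_1(\ell)e_j(\ell+\sigma)=e_{j+1}(\ell)$, the sums in \eqref{def:psi} telescope, and \eqref{poly} yields
\[
\ell+e_1(\ell)\psi(\ell+\sigma)-\psi(\ell)=\ell-\sum_{t=1}^p\theta_t(1-e_t(\ell))
=\E\Big[z-\sum_{j=1}^p\frac{\omega^j}{j}\Big]=\E\int_0^z(1-e^{-u})^p\,\mathrm du .
\]
For the last equality, note that $z-\sum_{j=1}^p\omega^j/j$ is an entire function of $z$ that vanishes at $0$ and has derivative $\omega^p$. (Its vanishing to order $p+1$ is equivalent to the linear system in \eqref{vander}.) The right side has modulus at most $e^{p/5}\E|z|^{p+1}\le3^{-p}$.

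Next, differentiating \eqref{psi-rep} with $\partial\omega/\partial\ell=1-\omega$ gives
\[
\psi'(\ell)=\frac12+\sum_{j=1}^{p-2}\frac{\E[\omega^j]}{(j+1)(j+2)}-\frac{p-1}{p}\,\E[\omega^{p-1}].
\]
By \eqref{moments} and $p\ge4$, we get $|\psi'(\ell)-\frac12|\le\frac1{12}+\frac1{27}<\frac18$.

At $\ell=0$ we have $\E[\omega]=1-e^{-\sigma/2}\in[0,\sigma/2]$ and $|\omega|\le\sqrt\sigma|\zeta|$. Hence $\E|\omega|^j\le(\sigma j)^{j/2}\le\sigma j\,20^{2-j}$ for $2\le j\le p-1$, and \eqref{psi-rep} gives $|\psi(0)-1|\le\sigma/4+20\sigma/19\le2\sigma$. This proves \eqref{slope}. Finally, $|a-1|\le2\sigma+\frac58\cdot\frac15<\frac15$.
\end{proof}

The cancellation \eqref{residual} holds only for small $|\ell|$. For large $|\ell|$ we use a different effect: kicks against the motion are accepted more often than kicks along it, and this dissipates energy. The next lemma joins the two regimes by a cutoff function.

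\begin{lemma}\label{lem:pointwise}
There is a function $b:\R\to(0,2]$ such that for all $\ell\in\R$,
\begin{align}\label{pointwise}
\mathcal E(\ell):=\ell-a(\ell)\Big(\ell-\frac\sigma2\Big)+a(\ell)\ln\frac{a(\ell)}{b(\ell-\sigma)}+b(\ell)-a(\ell)\le2\cdot3^{-p}.
\end{align}
\end{lemma}

\begin{proof}
Define
\[
\chi(\ell):=\min\big\{1,\,3^{-p}e^{\ell^2/(20s^2)}\big\},\qquad
b(\ell):=a(\ell+\sigma)\exp\Big(-\big(1-\chi(\ell+\sigma)\big)\Big(\ell+\frac\sigma2\Big)\Big).
\]
Since $1/(20s^2)=45p$ and $45/36>\ln3$, we have $\chi(\ell)=1$ whenever $|\ell|\ge1/6$. Hence $0<b\le\frac65e^{1/6+\sigma/2}\le2$.

Fix $\ell$, and write $\chi=\chi(\ell)$ and $\chi_+=\chi(\ell+\sigma)$. We have $\ln(a(\ell)/b(\ell-\sigma))=(1-\chi)(\ell-\sigma/2)$. Convexity of the exponential gives $b(\ell)\le a(\ell+\sigma)\big((1-\chi_+)e_1(\ell)+\chi_+\big)$. Therefore
\begin{align}\label{split}
\mathcal E(\ell)\le(1-\chi_+)A+\chi_+B+(\chi_+-\chi)\,a(\ell)\Big(\ell-\frac\sigma2\Big),
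\end{align}
where
\[
A:=\ell+e_1(\ell)a(\ell+\sigma)-a(\ell),\qquad
B:=\ell\big(1-a(\ell)\big)+\frac\sigma2a(\ell)+a(\ell+\sigma)-a(\ell).
\]
Write $1-a(\ell)=(1-a(0))-(a(\ell)-a(0))$. Then Lemma~\ref{lem:psi} and $\frac35+\frac58\le\frac54$ give
\begin{align}\label{B-bound}
B\le-\tfrac38|\ell|\min\{|\ell|,\tfrac15\}+\big(2|\ell|+\tfrac54\big)s^2 .
\end{align}

\textit{Case 1: $|\ell|\ge0.18$.} Here $\chi=\chi_+=1$. By \eqref{split} and \eqref{B-bound}, $\mathcal E(\ell)\le B\le|\ell|(-0.0675+9s^2)<0$.

\textit{Case 2: $|\ell|<0.18$.} Neither $\ell$ nor $\ell+\sigma$ is clipped, so $|A|\le3^{-p}$ by \eqref{residual}. By \eqref{B-bound}, $B\le-\frac38\ell^2+1.61s^2$. Moreover,
\[
|\ln\chi-\ln\chi_+|\le\frac{\sigma|2\ell+\sigma|}{20s^2}\le\frac{|\ell|+s^2/2}{10}\le0.02,
\]
and thus $|\chi_+-\chi|\le0.11\,\chi_+(|\ell|+s^2/2)$. The last term of \eqref{split} is then at most
\[
0.132\,\chi_+(|\ell|+s^2/2)^2\le\chi_+(0.14\,\ell^2+0.03\,s^2).
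\]
Altogether, $\mathcal E(\ell)\le3^{-p}+\chi_+(2s^2-\ell^2/5)$. If $\ell^2\ge10s^2$, the second term is nonpositive. Otherwise $(\ell+\sigma)^2\le11s^2$, so $\chi_+\le2\cdot3^{-p}$, and the second term is at most $4s^23^{-p}\le3^{-p}$.
\end{proof}

The third lemma bounds the entropy that a rare random kick can destroy. It compares the kick with a fictitious reverse kick made at rate $\beta$.

\begin{lemma}\label{lem:entropy}
Let $(X,V)$ be a finitely supported random vector in $\R^d\times\R^d$, and for each $x$ let $\mu_x$ be a distribution on a finite set $\mathcal C\subset\R^d$. Let $\gamma\in(0,1/2]$ and $\alpha,\beta:\mathcal C\times\R^d\to(0,2]$. Given $(X,V)$, draw $C\sim\mu_X$. Then set $V^+=V-C$ with probability $\frac\gamma2\alpha(C,V)$, and $V^+=V$ otherwise. It holds that
\[
H(X,V)-H(X,V^+)\le\frac\gamma2\,\E\Big[\alpha(C,V)\ln\frac{\alpha(C,V)}{\beta(C,V-C)}+\beta(C,V)-\alpha(C,V)\Big]+2\gamma^2 .
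\]
\end{lemma}

\begin{proof}
Let $\rho$ and $\rho^+$ be the probability mass functions of $(X,V)$ and $(X,V^+)$, and put
\[
\bar\alpha(x,v):=\frac\gamma2\sum_c\mu_x(c)\alpha(c,v),\qquad \bar\beta(x,v):=\frac\gamma2\sum_c\mu_x(c)\beta(c,v).
\]
Both lie in $[0,\gamma]$. Define $Y=\beta(C,V-C)/\alpha(C,V)$ if the kick is made, and $Y=(1-\bar\beta(X,V))/(1-\bar\alpha(X,V))$ if it is not. Then
\begin{align*}
\E\Big[Y\,\frac{\rho^+(X,V^+)}{\rho(X,V)}\Big]
&=\sum_{(x,v):\,\rho(x,v)>0}\Big(\big(1-\bar\beta(x,v)\big)\rho^+(x,v)+\frac\gamma2\sum_c\mu_x(c)\beta(c,v-c)\rho^+(x,v-c)\Big)\\
&\le\sum_{(x,u)}\rho^+(x,u)\big(1-\bar\beta(x,u)+\bar\beta(x,u)\big)=1,
\end{align*}
where we dropped the restriction on $(x,v)$ and substituted $u=v-c$ in the second sum. Jensen's inequality gives $H(X,V)-H(X,V^+)\le-\E[\ln Y]$.

The event that the kick is made contributes $\frac\gamma2\E[\alpha(C,V)\ln(\alpha(C,V)/\beta(C,V-C))]$ to $-\E[\ln Y]$. Its complement contributes the expectation of
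\[
(1-\bar\alpha)\ln\frac{1-\bar\alpha}{1-\bar\beta}\le(1-\bar\alpha)\frac{\bar\beta-\bar\alpha}{1-\bar\beta}
=\bar\beta-\bar\alpha+\frac{(\bar\beta-\bar\alpha)^2}{1-\bar\beta}\le\bar\beta-\bar\alpha+2\gamma^2,
\]
where we used $\ln u\le u-1$. Adding the two contributions completes the proof.
\end{proof}

\subsection{Proof of the main result in Section \ref{subsec:alg}}\label{subsec:pf-upper}

In this subsection Assumption~\ref{asp} holds and the parameters are those of Theorem~\ref{thm:upper}. Since $f(\cdot;\xi)$ is $1$-Lipschitz, Assumption~\ref{asp}(c) gives
\begin{align}\label{penalty}
F(x;\xi)\ge f(\Pi(x);\xi)\ge F(x^*;\xi),\qquad\text{and hence}\qquad \Delta(x)\ge f(\Pi(x))-f^*\ge0 .
\end{align}
The vector $g(x;\xi):=G(x;\xi)+r(x)$ is a subgradient of $F(\cdot;\xi)$ at $x$, of norm at most $2$. Its mean $\bar g(x)$ is a subgradient of $\Delta$ at $x$. Let $\mu_x$ be the law of $\mathrm{round}_\delta(\frac s4g(x;\xi))$. The mean of $\mu_x$ is $\frac s4\bar g(x)$.

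We fix a stage $j$ and condition on its starting point $x^0\in\cB\cap h\delta\Z^d$. We let the inner loop run for all $k=1,\ldots,M$ and put $x^{M+1}=x^M+hv^M$. The index $\iota$ is independent of this sequence. Write
\begin{align}\label{def:tau}
\gamma:=\gamma_j,\qquad N:=\gamma M,\qquad \tau:=\frac{8h}{s\gamma}=\frac{8}{sN\sqrt S}.
\end{align}
Since $(7/6)^{J-1}\le1/\epsilon$, we have $N\le\Lambda L$. The following crude bounds then follow from \eqref{def:L} and \eqref{params}:
\begin{align}\label{crude}
d\le\Lambda,\qquad 25\le S\le\Lambda^2,\qquad N\le\Lambda^2,\qquad \gamma\le\tfrac12,\qquad \delta\sqrt d\le\tfrac s2,\qquad 3^{-p}\le\Lambda^{-2}.
\end{align}

One count of the possible states bounds both the memory and the entropy.

\begin{lemma}\label{lem:range}
Every proposed kick satisfies $\|c\|\le s$. For $0\le k\le M$ we have $\|x^k\|\le M$, and each of the $2d$ coordinates of $(x^k,v^k)$ lies in a fixed set of at most $\Lambda^{18}$ numbers. In particular, $H(x^k,v^k)\le S$.
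\end{lemma}

\begin{proof}
By \eqref{crude}, $\|c\|\le s/2+\delta\sqrt d\le s$. Hence $\|v^k\|\le Ms\le M$ and $\|x^k\|\le1+hM^2s\le M$. By induction, $v^k\in\delta\Z^d$ and $x^k\in h\delta\Z^d$. As $h\le1$, each coordinate takes at most
\[
\frac{3M}{h\delta}=\frac{3M^2\sqrt S}{\delta}\le3\Lambda^{17}\le\Lambda^{18}
\]
values. Therefore $H(x^k,v^k)\le36dL\ln2\le S$.
\end{proof}

We now show that the potential \eqref{def:pot} almost descends.

\begin{lemma}\label{lem:potential}
For $1\le k\le M$, we have $\cP_k\le\cP_{k-1}+\gamma3^{-p}+2\gamma^2$. Consequently,
\begin{align}\label{energy}
\E\Big[\frac{\Delta(x^k)}{\tau}+\frac{\|v^k\|^2}{2}\Big]\le\frac{\Delta(x^0)}{\tau}+S+3\qquad\forall\,0\le k\le M.
\end{align}
\end{lemma}

\begin{proof}
The law of step $k$ is unchanged if we always draw $c\sim\mu_{x^k}$ and then make the kick with probability $\frac\gamma2a(\ell,\sigma)$, where $\ell=\langle c,v^{k-1}\rangle$ and $\sigma=\|c\|^2\le s^2$. We estimate the three parts of $\cP_k-\cP_{k-1}$ separately.

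By convexity, $\Delta(x^k)-\Delta(x^{k-1})\le h\langle\bar g(x^k),v^{k-1}\rangle$. Since $c$ has conditional mean $\frac s4\bar g(x^k)$, the choice of $\tau$ gives
\[
\frac1\tau\E\big[\Delta(x^k)-\Delta(x^{k-1})\big]\le\frac{4h}{s\tau}\E[\ell]=\frac\gamma2\E[\ell].
\]
A kick changes $\|v\|^2/2$ by $-(\ell-\sigma/2)$, so
\[
\frac12\E\big[\|v^k\|^2-\|v^{k-1}\|^2\big]=-\frac\gamma2\E\Big[a(\ell,\sigma)\Big(\ell-\frac\sigma2\Big)\Big].
\]
The map $(x,v)\mapsto(x+hv,v)$ is injective, so $H(x^{k-1},v^{k-1})=H(x^k,v^{k-1})$. Apply Lemma~\ref{lem:entropy} to $(X,V)=(x^k,v^{k-1})$ with
\[
\alpha(c,v)=a(\langle c,v\rangle,\|c\|^2),\qquad \beta(c,v)=b(\langle c,v\rangle,\|c\|^2),
\]
where $b(\cdot,\sigma)$ is the function of Lemma~\ref{lem:pointwise}. Because $\langle c,v^{k-1}-c\rangle=\ell-\sigma$, we obtain
\[
H(x^{k-1},v^{k-1})-H(x^k,v^k)\le\frac\gamma2\E\Big[a(\ell,\sigma)\ln\frac{a(\ell,\sigma)}{b(\ell-\sigma,\sigma)}+b(\ell,\sigma)-a(\ell,\sigma)\Big]+2\gamma^2 .
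\]
The three estimates add up to $\frac\gamma2\E[\mathcal E(\ell)]+2\gamma^2$, and \eqref{pointwise} proves the first claim.

The initial state is deterministic and $v^0=0$, so $\cP_0=\Delta(x^0)/\tau$. By \eqref{crude},
\[
M(\gamma3^{-p}+2\gamma^2)=N3^{-p}+2N^2/M\le3 .
\]
Together with $H(x^k,v^k)\le S$, this gives \eqref{energy}.
\end{proof}

The energy bound and convexity imply that each stage contracts the gap.

\begin{lemma}\label{lem:stage}
Conditionally on $y^{j-1}=x^0$,
\begin{align}\label{stage}
\E[\Delta(y^j)]\le\frac57\Delta(y^{j-1})+\frac{4300\sqrt d\,L}{N}.
\end{align}
\end{lemma}

\begin{proof}
Put
\[
D_k:=\tfrac12\E\|x^k-x^*\|^2,\qquad U_k:=\tfrac1\tau\E[\Delta(x^k)],\qquad K_k:=\tfrac12\E\|v^k\|^2 .
\]
Let $1\le k\le M$. Expanding $x^{k+1}=x^k+hv^k$ and $x^{k-1}=x^k-hv^{k-1}$ gives
\begin{align}\label{second-diff}
D_{k+1}-2D_k+D_{k-1}=h\,\E\langle x^k-x^*,v^k-v^{k-1}\rangle+h^2(K_k+K_{k-1}).
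\end{align}
By convexity and \eqref{penalty}, every sample satisfies
\[
\langle g(x^k;\xi),x^k-x^*\rangle\ge F(x^k;\xi)-F(x^*;\xi)\ge0 .
\]
Let $c$, $\ell$ and $\sigma$ be as in the proof of Lemma~\ref{lem:potential}. We have $\frac45\le a\le\frac65$, $\|c-\frac s4g(x^k;\xi)\|\le\delta\sqrt d$ and $\|x^k-x^*\|\le2M$. Hence
\begin{align*}
\E\langle x^k-x^*,v^k-v^{k-1}\rangle&=-\frac\gamma2\E\big[a(\ell,\sigma)\langle c,x^k-x^*\rangle\big]\\
&\le-\frac{\gamma s}{10}\E[\Delta(x^k)]+\frac65\gamma\delta\sqrt d\,M\le h\Big(-\frac45U_k+1\Big).
\end{align*}
The last step uses \eqref{def:tau} and the bound $\frac65\gamma\delta\sqrt d\,M/h=\frac65N\sqrt S\,\delta\sqrt d\,M\le\frac65\Lambda^{-1/2}\le1$, which follows from \eqref{crude}.

Insert this into \eqref{second-diff}, multiply by $w_k:=M+1-k$, and sum over $k=1,\ldots,M$. Since $v^0=0$, we have $D_1=D_0\le2$, so the left sides sum to $D_{M+1}-D_0\ge-2$. Since $K_0=0$ and $w_k$ is decreasing, $\sum_kw_kK_{k-1}\le\sum_kw_kK_k$. Using \eqref{energy} to eliminate $K_k$, we arrive at
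\[
-\frac{2}{h^2}\le\sum_{k=1}^Mw_k\Big(-\frac45U_k+2K_k+1\Big)
\le\sum_{k=1}^Mw_k\Big(-\frac{14}5U_k+\frac{2\Delta(x^0)}{\tau}+2S+7\Big).
\]
Now $\mathbb P(\iota=k)=w_k/W$ with $W=\sum_kw_k\ge M^2/2$, and $2/(h^2W)\le4S$. Dividing by $W$ and using $6S+7\le7S$, we find
\[
\E[\Delta(x^\iota)]\le\frac57\Delta(x^0)+\frac52S\tau
=\frac57\Delta(x^0)+\frac{20\sqrt S}{sN}
=\frac57\Delta(x^0)+\frac{3000\sqrt{2d}\,L}{N}.
\]
Finally, $y^j\in\cB$, and \eqref{penalty} gives $\Delta(y^j)\le\Delta(x^\iota)+h\delta\sqrt d\le\Delta(x^\iota)+1/N$. As $3000\sqrt2+1\le4300$, the bound \eqref{stage} follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:upper}}]
We show by induction that $\E[\Delta(y^j)]\le(6/7)^j$. For $j=0$ this holds because $f(0)-f^*\le\|x^*\|\le1$. For $j\ge1$, Lemma~\ref{lem:stage}, \eqref{params} and $4300/2^{15}<1/7$ give
\[
\E[\Delta(y^j)]\le\frac57\Big(\frac67\Big)^{j-1}+\frac17\Big(\frac67\Big)^{j-1}=\Big(\frac67\Big)^j .
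\]
Since $y^J\in\cB$, we conclude that $\E[f(y^J)]-f^*=\E[\Delta(y^J)]\le\epsilon$.

Between queries the algorithm stores the lattice coordinates of the current $x$ and $v$, and the counters $j$, $k$ and $\iota$. By Lemma~\ref{lem:range}, this takes $36dL+\cO(L)$ bits.

The number of queries is at most a sum of $JM$ independent Bernoulli variables, whose mean is
\[
\bar N=\sum_{j=1}^J\gamma_jM\le7\cdot2^{15}\sqrt d\,L\Big(\frac76\Big)^{J-1}\le\frac{2^{18}\sqrt d\,L}{\epsilon}.
\]
By the Chernoff bound, such a sum reaches a level $t\ge6\bar N$ with probability at most $2^{-t}$. For $t=2^{21}\sqrt d\,L/\epsilon$, this probability is at most $2^{-L}\le\epsilon$. Returning $0$ on that event adds at most $\epsilon$ to the expected error, and counting the queries takes $\cO(L)$ further bits.
\end{proof}

\subsection{Proof of the main result in Section \ref{subsec:lower}}\label{subsec:pf-lower}

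\begin{proof}[\textbf{Proof of Theorem \ref{thm:lower}}]
Let $m=\min\{d,\lfloor1/(16\epsilon^2)\rfloor\}\ge1$ and $q=4\epsilon\sqrt m\le1$. Let $\xi=0$ with probability $1-q$, and $\xi=i$ with probability $q/m$ for each $1\le i\le m$. Draw $u$ uniformly from $\{-1,1\}^m$, and set
\[
f(x;0)=0,\qquad f(x;i)=\big|x_i-u_i/\sqrt m\big| .
\]
Choose $G(\cdot;i)$ to depend on $u$ only through $u_i$. Assumption~\ref{asp} holds with $x^*=(u/\sqrt m,0)$, and $f^*=0$.

The index $i$ is absent from the first $N$ samples with probability at least $1-Nq/m$. On that event $\hat x$ is independent of $u_i$, so $|\hat x_i-u_i/\sqrt m|$ has conditional mean at least $1/\sqrt m$. Averaging the guarantee of the algorithm over $u$, we get
\[
\epsilon\ge\E[f(\hat x)]\ge\frac{q}{\sqrt m}\Big(1-\frac{Nq}{m}\Big)=4\epsilon\Big(1-\frac{Nq}{m}\Big).
\]
Thus $N\ge3m/(4q)=3\sqrt m/(16\epsilon)$. The theorem follows because $m\ge\min\{d,1/(32\epsilon^2)\}$ and $3/(16\sqrt{32})>1/31$.
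\end{proof}

\end{document}
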